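\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the stability of the big crunch inside an Anti-de Sitter bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein-scalar field equations near a Coleman-De Luccia bubble
through which a de Sitter vacuum decays to a vacuum of negative energy. We impose
two explicit conditions on the symmetric solution, which we verify for a family
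of quartic potentials, and no symmetry on the perturbation. We describe the whole
maximal development of every nearby data set. Each observer either reaches a
Kasner-like curvature singularity in finite time, or ends in the false vacuum, or
accompanies the wall forever, and all observers swallowed by the bubble are of
the first kind. Thus the Coleman-De Luccia crunch is globally nonlinearly stable,
and the perturbed space-times are $C^2$-inextendible.
\end{abstract}

\maketitle

\section{Introduction}

A self-gravitating scalar field $\varphi$ on a $(1+3)$-dimensional Lorentzian
manifold $(M,g)$ obeys
\begin{equation}\label{E}
\Ric_g=d\varphi\otimes d\varphi+V(\varphi)g,\qquad \square_g\varphi=V'(\varphi).
\end{equation}
Our potential is a double well with a de Sitter false vacuum and an Anti-de
Sitter true vacuum:
\begin{itemize}
\item[(V)] $V$ is smooth, each of its derivatives is polynomially bounded, and
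$V(\pm\infty)=+\infty$. It has exactly three critical points
$\varphi_f<\varphi_m<\varphi_t$, with $V(\varphi_t)<0<V(\varphi_f)$ and
$V''(\varphi_f)>0$.
\end{itemize}
Coleman and De Luccia \cite{CDL} described the decay of a false vacuum by the
nucleation of an $O(3,1)$-invariant bubble. They found that when the true vacuum
has negative energy, the interior of the bubble collapses in a big crunch. Their
argument relies on the exact symmetry. The problem we solve is whether the whole
picture survives an arbitrary small perturbation of the initial data: an
expanding wall, the false vacuum outside, and a curvature singularity that nobody
inside can avoid. Continuous dependence on the data cannot decide this, because
the interior has infinite volume and its remote parts are determined by the wall
at arbitrarily late times.

The geometry is the following. Let
$dS=\{-X_0^2+X_1^2+\dots+X_4^2=1\}$ be de Sitter space, and put $w:=X_4$. A
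\emph{bubble} is a solution of \eqref{E} of the form
\begin{equation}\label{bubble}
g_0=\Omega(w)^2g_{dS},\qquad \varphi_0=\Phi(w),\qquad |w|<R_0,
\end{equation}
where $R_0>1$, and $\Omega$, $\Phi$ are smooth with $\Omega>0$, $\Phi'>0$. The
same formulas on the sphere $S^4$ give the Coleman-De Luccia instanton. The
\emph{nucleation data} are those induced on $\{X_0=0\}\simeq S^3$. In the wall
region $|w|<1$ we put $w=\tanh\eta$ and $b:=\Omega/\cosh\eta$. Then $g_0$ is the
warped product $b^2(d\eta^2+g_{dS^3})$, and the squared masses of the scalar
Kaluza-Klein fields on $dS^3$ form the spectrum of
\begin{equation}\label{L}
L:=-\frac{d^2}{d\eta^2}+\frac12\varphi_0'^2
+\varphi_0'\Big(\frac1{\varphi_0'}\Big)''-3,
\qquad \varphi_0':=\frac{d\varphi_0}{d\eta}.
\end{equation}
This operator is self-adjoint on $L^2(\R_\eta)$ with domain $H^2$, and its
essential spectrum is $[1,\infty[$. The regions $\pm w>1$, $X_0>0$, are the
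beginnings of two open Friedmann universes $-dT^2+a(T)^2g_{\mathbb H^3}$. The one
with $w>1$ is the interior of the bubble. We shall see that it recollapses, and
that $J:=a^3\,d\varphi_0/dT$ has a finite limit $J_\infty$ at its end. We assume:
\begin{itemize}
\item[(H1)] $L$ has no eigenvalue in $]-\infty,0]$;
\item[(H2)] $J_\infty\neq0$.
\end{itemize}
Both conditions concern ordinary differential equations. The first says that the
wall carries no tachyonic or massless scalar. The second is necessary, since
without it the symmetric solution itself has no crunch.

Our main result is Theorem \ref{main}. In the maximal development of any data
close to the nucleation data, a future inextendible causal curve has one of three
fates. It ends in finite time at a singularity of Kasner type where the curvature
blows up, or the solution converges along it to de Sitter space, or the solution
converges along it to the unperturbed wall. The first case occurs as soon as the
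curve enters the bubble, and geodesics of the other two kinds are complete. In
particular strong cosmic censorship, in its $C^2$ form, holds for all these data.

The proof treats the three regimes by one method, because each is governed by a
conformally flat self-similar solution. Section 2 identifies these models and
checks (H1) and (H2) for a family of quartic potentials. In Section 3 we show
that their non-decaying modes are changes of gauge or of Kasner parameters. In
Section 4 we deduce that the distance to the model, modulo diffeomorphisms, is
halved from one scale to the next. Section 5 iterates this step along a single
causal curve, so that no global gauge is needed, and yields a localized crunch
theorem. The last section assembles the global result.

Let us place this work in the literature. For a false vacuum of zero energy,
Abbott and Coleman \cite{AC} showed that gravitational collapse persists under
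small departures from $O(3,1)$ symmetry. Their result is a singularity theorem,
and it does not determine the nature or the extent of the singularity. Later
studies are numerical or use symmetry or the thin wall approximation, see
\cite{East,Esp,LS}. The operator $L+3$ was found by Garriga, Montes, Sasaki and
Tanaka \cite{GMST} in their linear analysis. The passage from a warped de Sitter
slicing to a Sturm-Liouville operator, whose spectrum decides growth or decay,
was made rigorous for a linear field near a de Sitter brane by Bachelot
\cite{Ba}, and we use this separation of variables in Section 3. Without gravity,
the nonlinear stability of a thin wall was studied by Wong \cite{Wo}.

The stability of the false vacuum is due to Ringstr\"om \cite{Ri}. Stable
singularity formation on closed manifolds is proved in \cite{RS,FRS,FU,OPR}. The
localized theorems of \cite{BO,BOZ} concern $V=0$, and that of Franco-Grisales
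\cite{FG} requires distinct Kasner exponents. None of them applies to the
isotropic crunch with a potential that occurs here, so we give an independent
proof. Three ideas are borrowed: the removal of growing gauge modes in a static
patch from Hintz and Vasy \cite{HV}, the gain of decay from high derivatives in
similarity variables from the theory of self-similar blow-up \cite{DS}, and the
iteration over slabs of fixed length from \cite{Ma}.

\section{The Symmetric Bubble}

On $\{X_0+X_3>0\}$ we use the coordinates $t=-1/(X_0+X_3)$, $x=|t|(X_1,X_2)$,
$z=|t|X_4$. We write $y=(x,z)$ and $m=-dt^2+dy^2$. Then
\[
w=z/|t|,\qquad g_0=F^2m,\qquad F=\Omega(w)/|t|.
\]
The wall is the wedge $t<-|z|$, where
\begin{equation}\label{wall}
t=-e^{-\tau}\cosh\eta,\quad z=e^{-\tau}\sinh\eta,\quad
g_0=b^2\big(d\eta^2-d\tau^2+e^{2\tau}dx^2\big).
\end{equation}
In the wedges $\pm z>|t|$ we put $t=\varrho\sinh\theta$,
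$|z|=\varrho\cosh\theta$. There
\[
g_0=a^2(-d\theta^2+g_{\mathbb H^3}),\qquad
g_{\mathbb H^3}=\varrho^{-2}(d\varrho^2+dx^2),
\]
and $a$, $\varphi_0$ depend only on $\theta$. With $dT=a\,d\theta$, a dot for
$d/dT$, $H=\dot a/a$ and $e=\frac12\dot\varphi_0^2+V(\varphi_0)$, we have
\begin{equation}\label{FL}
\dot J=-a^3V'(\varphi_0),\quad H^2=\frac1{a^2}+\frac e3,\quad
\dot H=-\frac{\dot\varphi_0^2}2-\frac1{a^2},\quad \dot e=-3H\dot\varphi_0^2.
\end{equation}
We continue these two solutions to their maximal intervals $\theta<\theta_\pm$.
For $o\in\mathbb H^3$ and $\kappa>0$ we define, with an orthonormal frame at $o$,
\[
\chi^\pm(t,y):=\big(\theta_\pm+\kappa t,\ \exp_o(\kappa y)\big)\in
\R_\theta\times\mathbb H^3,\qquad t<0 .
\]

\begin{Proposition}\label{ode}
Assume (V). In the wedge $-z>|t|$ we have $\varphi_0\leq\Phi(-1)$ and
$\theta_-<\infty$. In the wedge $z>|t|$, $a$ returns to $0$ and $J$ has a finite
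limit $J_\infty$. If $J_\infty\neq0$, with sign $\varsigma$, then
$\theta_+<\infty$, and there are numbers $\ell^2=O(\kappa^3)$ and
$c=O(|\log\kappa|)$ such that, as $\kappa\to0$,
\begin{align}
(\chi^-)^*(g_0,\varphi_0)&\longrightarrow\big((H_ft)^{-2}m,\ \varphi_f\big),
\qquad 3H_f^2:=V(\varphi_f),\label{limD}\\
(\chi^+)^*(\ell^{-2}g_0,\varsigma\varphi_0-c)&\longrightarrow
\big(|t|\,m,\ -\sqrt{3/2}\,\log|t|\big),\label{limK}
\end{align}
in $C^\infty$ on the compact subsets of $\{t<0\}$, uniformly in $o$.
\end{Proposition}

\begin{proof}
On $dS$ we have $|dw|^2=1-w^2$ and $\nabla^2w=-wg_{dS}$. Hence
$V'(\Phi(\pm1))=\mp4\Omega^{-2}\Phi'(\pm1)$, which forces
$\varphi_f<\Phi(-1)<\varphi_m<\Phi(1)<\varphi_t$. Both universes start with
$a=0$, $\dot\varphi_0=0$. While $H>0$ the energy $e$ decreases, so $\varphi_0$
stays in the component of $\{V\leq V(\Phi(\pm1))\}$ where it started.

Suppose that $H$ remains positive. The solution is then global, and by the
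equation for $\dot H$, $\dot\varphi_0^2$ and $a^{-2}$ are integrable at infinity.
The second and third derivatives of $\varphi_0$ are bounded, so
$\dot\varphi_0$, $\ddot\varphi_0$ and $V'(\varphi_0)$ tend to $0$. Therefore
$\varphi_0$ tends to the bottom of its well, and $3H^2$ tends to the value of $V$
there.

For $z<0$ this is what happens, since $H\geq H_f$. Then $\theta_-<\infty$, and
$d(1/a)/d\theta=-H$ gives $1/a\sim H_f(\theta_--\theta)$. For $z>0$ it is
impossible, since $V(\varphi_t)<0$. So $H$ becomes negative, and we use
$N=-\log a$ as time. We have $e-\min V\leq Ce^{6N}$ and $H$ decreases, so the
solution continues up to $N=\infty$. For large $N$,
$H^2\geq\frac12e^{2N}+\frac16\dot\varphi_0^2$. It follows that
$|d\varphi_0/dN|\leq\sqrt6$, that $V(\varphi_0)$ and $V'(\varphi_0)$ are $O(N^p)$
for some $p$, and that $dJ/dN=O(N^pe^{-4N})$. Thus $J$ converges.

If $J_\infty\neq0$, then $d(a^2)/d\theta=2a^3H\to-2|J_\infty|/\sqrt6$. So
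$\theta_+<\infty$ and
\[
a^2\sim\frac{2|J_\infty|}{\sqrt6}(\theta_+-\theta),\qquad
\frac{d\varphi_0}{d\theta}=\frac J{a^2}\sim
\frac{\varsigma\sqrt{3/2}}{\theta_+-\theta}.
\]
Take $\ell=\kappa a$ and $c=\varsigma\varphi_0$ at $\theta=\theta_+-\kappa$. The
left sides of \eqref{limD} and \eqref{limK} are Friedmann solutions with spatial
curvature $-\kappa^2$. Their potentials are $V$ and
$\ell^2V(\varsigma(\cdot+c))$, and the latter tends to $0$ in $C^\infty_{loc}$.
Their data at $t=-1$ converge to those of the right sides, and we conclude by
continuous dependence.
\end{proof}

If $J_\infty=0$, the same estimates give $\dot\varphi_0=O(N^pe^{-N})$, and the
curvature invariants stay bounded although $a$ vanishes in finite time. This is
why (H2) is necessary. Under (H2), the bubble $(F^2m,\varphi_0)$ is defined on
\[
\cO:=\{t<|z|\tanh\theta_\pm\ \text{ for }\pm z\geq0\},
\]
which is a past set of Minkowski space. It is invariant under the dilations and
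the translations in $x$.

\begin{Proposition}\label{quartic}
There is a three-parameter family of quartic polynomials satisfying (V), each of
which has a bubble satisfying (H1) and (H2).
\end{Proposition}

\begin{proof}
\emph{Existence.} Let $\Delta=(1-w^2)\partial_w^2-4w\partial_w$. Given small
parameters $(\alpha,\nu,\omega)$, we look for $\Phi=\nu f$, $\Omega=1/Y$ and
$\mu\in\R$ such that $f'(0)=Y(0)=1$, $Y'(0)=0$, and
\[
2Y''=\nu^2f'^2Y,\qquad Y^2\Delta f-2(1-w^2)YY'f'=-\mu f-\alpha f^2+\omega f^3 .
\]
When the parameters vanish, $f=w$, $Y=1$, $\mu=4$ is a solution. Let
$\mathcal A_j$ be the space of power series with
$\sum(1+n)^j2^n|f_n|<\infty$. The first equation determines
$Y\in\mathcal A_2$ analytically in terms of $\nu$ and $f\in\mathcal A_2$. In
\[
(\Delta+4)w^n=n(n-1)w^{n-2}-(n-1)(n+4)w^n,
\]
the $\mathcal A_0$ norm of the first term is at most a quarter of that of the
second. Hence $(f,\mu)\mapsto(\Delta+4)f+\mu w$ is an isomorphism from
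$\{f\in\mathcal A_2;\ f_1=0\}\times\R$ onto $\mathcal A_0$, and the implicit
function theorem gives a solution on $|w|<2$. For $\nu=\omega=0$ it is
\begin{equation}\label{fexp}
f=w+\frac\alpha{12}(2w^2-1)+\frac{\alpha^2}{42}w^3+O(\alpha^3).
\end{equation}
The equation for $Y$ says that $\Ric_{g_0}-d\Phi\otimes d\Phi=\mathcal Vg_0$ for
a function $\mathcal V=3+O(\nu^2)$, and the Bianchi identity gives
$d\mathcal V=(\square_{g_0}\Phi)\,d\Phi$. So we have a bubble for
\[
V(\varphi)=V(0)-\frac\mu2\varphi^2-\frac\alpha{3\nu}\varphi^3
+\frac\omega{4\nu^2}\varphi^4,\qquad V(0)=3+O(\nu^2).
\]
We take $0<\omega\ll\nu\ll\alpha\ll1$. The critical points are $0$ and two simple
ones, close to $-\mu\nu/\alpha$ and of order $\alpha\nu/\omega$. The value at the
former is $3+O(\nu^2/\alpha^2)$, and the value at the latter tends to $-\infty$
as $\omega\to0$. Thus (V) holds.

\emph{Condition (H1).} For $q=h(w)/(f'(w)\cosh\eta)$, an integration by parts
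gives $\|q\|^2=\int_{-1}^1h^2f'^{-2}dw$ and
\[
\langle Lq,q\rangle=\int_{-1}^1\frac{1-w^2}{f'^2}\Big[(1-w^2)
\Big(h'^2+\frac12\Phi'^2h^2\Big)-6w\frac{f''}{f'}h^2\Big]dw .
\]
When the parameters vanish, the bottom of the spectrum is the simple isolated
eigenvalue $0$, with $h=1$. For $\nu=\omega=0$, \eqref{fexp} shows that
$h=1+\alpha w/2$ gives $Lq=O(\alpha^2)$, $\|q\|^2=2+O(\alpha)$ and
$\langle Lq,q\rangle=\frac4{15}(1-\frac67)\alpha^2+O(\alpha^3)$. So the lowest
eigenvalue is $\frac2{105}\alpha^2+O(\alpha^3)>0$. It stays positive for small
$\nu$ and $\omega$.

\emph{Condition (H2).} First let $\omega=0$. Then $V'<0$ on $]0,\infty[$, so $J$
and $\varphi_0$ increase in the interior universe. If $H$ stayed positive, $e$
would be bounded and $\dot\varphi_0^2=2(e-V)$ integrable. Then $\varphi_0$ would
be bounded, and $V'(\varphi_0)\to0$ as above, which is absurd. So $H$ becomes
negative, and $e$ increases from then on. Moreover $\varphi_0$ is unbounded, for
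otherwise the previous proof would apply with $J_\infty>0$ and give
$\varphi_0\to\infty$. From
$d|H|/d\varphi_0\geq\dot\varphi_0/2\gtrsim\varphi_0^{3/2}$ we get $V/H^2\to0$,
hence $\dot\varphi_0^2\leq7H^2$ eventually. Thus $N\to\infty$, and for some
$J_0>0$ and every large $N_1$ we have $J>J_0$ and $0<\varphi_0<3N$ at $N=N_1$.

These inequalities at $N_1$ persist for small $\omega>0$. As long as
$J\geq J_0/2$ and $0<\varphi_0\leq3N$, we have $|V|+|V'|\leq CN^4$ uniformly in
$\omega$. Hence $0<d\varphi_0/dN\leq\sqrt7$ and $|dJ/dN|\leq CN^4e^{-6N}$. For
$N_1$ large these bounds propagate to $N=\infty$, and $J_\infty\geq J_0/2$.
\end{proof}

\section{Kaluza-Klein Masses and Non-Decaying Modes}

From now on (V), (H1) and (H2) are in force. We write $(g_0=F^2m,\varphi_0)$ for
any of the three models
\[
\begin{array}{llll}
\text{(W)}& F=\Omega(w)/|t|,&\varphi_0=\Phi(w),&\text{potential }V,\\
\text{(D)}& F=1/(H_f|t|),&\varphi_0=\varphi_f,&\text{potential }V,\\
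\text{(K)}& F=|t|^{1/2},&\varphi_0=-\sqrt{3/2}\,\log|t|,&\text{potential }0.
\end{array}
\]
The \emph{translations of the model} are those in $x$ for (W), and those in $y$
for (D) and (K). For (D) and (K) we put $\cO=\{t<0\}$. The model (K) is the
member $A=0$ of the Kasner family
\[
g_A=|t|\big(-dt^2+\langle|t|^{2A}dy,dy\rangle\big),\qquad
\varphi_A=-\beta_A\log|t|,\qquad\beta_A=\sqrt{3/2-\operatorname{tr}A^2},
\]
where $A$ is a small symmetric trace-free matrix. The Kasner exponents are the
eigenvalues of $(1+2A)/3$. The map $D^A_\lambda(t,y)=(\lambda t,\lambda^{1-A}y)$
pulls $(g_A,\varphi_A)$ back to
$(\lambda^3g_A,\varphi_A-\beta_A\log\lambda)$. For (W) and (D) we always take
$A=0$.

Fix $1<R'<\min(R_0,3/2)$ and let $\cN=\{t<0,\ |y|\leq R'|t|\}$. We represent a
solution of the linearization of \eqref{E} by the components of
$u=(F^{-2}\delta g,\delta\varphi)$. The set of solutions is invariant under
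$S=t\partial_t+y\cdot\partial_y$ and under the translations of the model. A smooth
function on $\cN$ has \emph{exponent} $\sigma\in\mathbb C$ if a power of
$S+\sigma$ annihilates it, and it is a \emph{pure mode} if $S+\sigma$ does. Every
vector field $X$ gives a solution
\[
\cG X:=(F^{-2}\mathcal L_Xg_0,\ X\varphi_0),
\]
which has exponent $\sigma$ if the components of $X$ have exponent $\sigma-1$. In
case (K) there are also the solutions of exponent $0$
\[
u_{B,c}:=(2\log|t|\,\langle Bdy,dy\rangle,\ c),
\]
with $B$ symmetric and trace-free. We set $u_{B,c}=0$ in the other two cases.

\begin{Theorem}\label{modes}
Let $E$ be a finite-dimensional space of smooth linearized solutions on $\cN$,
invariant under $S$ and under the generators of the translations of the model.
Suppose that all its exponents satisfy $\Re\sigma\geq0$. Then each element of $E$
has the form $\cG X+u_{B,c}$, with $X$ smooth on $\cN$.
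\end{Theorem}

\begin{proof}
\emph{Reduction to translation invariant solutions.} The kernel of $\cG$ consists
of conformal Killing fields of $m$, which are polynomials of degree at most two.
If $u=\cG X+u_{B,c}$ has exponent $\sigma$, some polynomial in $S$ therefore
annihilates the components of $X$. By projection we may then assume that these
have exponent $\sigma-1$, and that $u_{B,c}=0$ unless $\sigma=0$.

We argue by descending induction on $\Re\sigma$. Let $u\in E$ have exponent
$\sigma$, and let $\partial_i$ generate the translations. Then $\partial_iu\in E$
has exponent $\sigma+1$, so $\partial_iu=\cG X_i$ with $X_i$ of exponent
$\sigma$. The field $\partial_iX_j-\partial_jX_i$ lies in $\ker\cG$ and has
exponent $\sigma+1$. A non-zero polynomial has no exponent with positive real
part, so this field vanishes. Radial integration in the translation variables
gives $X$, of exponent $\sigma-1$, with $\partial_iX=X_i$. Replacing $u$ by
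$u-\cG X$, we are left with a translation invariant solution of exponent
$\sigma$.

\emph{Cases (D) and (K).} Now $u$ depends only on $t$. A field $X(t)$ of exponent
$\sigma-1$ removes the components $\delta g_{0\mu}$. Write
$\delta g_{ij}=2F^2(\alpha\delta_{ij}+B_{ij})$ with $B$ trace-free, and
$\xi=\delta\varphi$. If $V_0$ is the potential of the model, the equations give
\[
(F^2B')'=0,\qquad 6\frac{F'}F\alpha'=\varphi_0'\xi',\qquad
(F^2\xi')'+3F^2\varphi_0'\alpha'+F^4V_0''\xi=0,
\]
where the primes on functions of $t$ denote $d/dt$. Constant $\alpha$ and $B$ are
produced by fields $X$ linear in $y$. For (D), $\alpha$ is constant, the other
solution $B$ has exponent $-3$, and the exponents of $\xi$ solve
$\sigma(\sigma+3)+V''(\varphi_f)/H_f^2=0$, so they have negative real part. For
(K), $B=B_0+B_1\log|t|$, $\xi=c+c_1|t|^{-3/2}$ and $\alpha'=-\xi'/\sqrt6$. The
part proportional to $c_1$ is produced by a multiple of $F^{-1}\partial_t$, and
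what remains is $u_{B_1,c}$.

\emph{Case (W).} A metric independent of $x$ can be written
\[
\gamma+e^{2\rho}(e^{2f})_{ij}(dx^i+\mathcal A^i)(dx^j+\mathcal A^j),
\]
where $\gamma$, $\rho$, the trace-free matrix $f$ and the one-forms
$\mathcal A^i$ live on the $(t,z)$-plane. For the bubble, $\rho=\log F$ and
$f=\mathcal A^i=0$. By $O(2)$ invariance the linearized equations split into
three sectors.

We shall twice use a continuation principle. Let $\upsilon(t,z)$ have exponent
$\sigma$ and solve a dilation invariant equation with smooth coefficients and
principal part $\partial_t^2-\partial_z^2$. If $\upsilon=0$ for $|w|\leq1$, then
$\upsilon=0$ for $|w|\leq R'$. Indeed, applying a power of $S+\sigma$, we may
assume that $\upsilon=|t|^{-\sigma}h(w)$. The vector $Z=(h,h')$ then satisfies
$|Z'|\leq C|1-w^2|^{-1}|Z|$ and vanishes to infinite order at $\pm1$, so it is
zero by Gronwall's lemma.

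\emph{Vector sector.} The equation $d(F^4*_\gamma d\mathcal A^i)=0$ says that
$F^2(\partial_t\mathcal A^i_z-\partial_z\mathcal A^i_t)$ is constant. Its
exponent is $\sigma+3\neq0$, so it vanishes. Hence $\mathcal A^i=dX^i$, and the
perturbation is $\cG(X^i\partial_{x^i})$.

\emph{Tensor sector.} Here $\square_{g_0}f=0$, which in the coordinates
\eqref{wall} reads
\begin{equation}\label{tensor}
\partial_\tau^2f+2\partial_\tau f-b^{-2}\partial_\eta(b^2\partial_\eta f)=0 .
\end{equation}
A pure mode is $e^{\sigma\tau}f_0(\eta)$, where $f_0$ is $(\cosh\eta)^{-\sigma}$
times a smooth function of $\tanh\eta$. Since $b=O(e^{-|\eta|})$, we obtain
$\int b^2(|f_0'|^2+\sigma(\sigma+2)|f_0|^2)\,d\eta=0$. If $f_0\neq0$ and
$\Re\sigma\geq0$, this forces $\sigma=0$ and $f_0$ constant. A Jordan chain would
give a solution $\tau+f_1(\eta)$ with $f_1'$ bounded. Integrating \eqref{tensor}
against $b^2$ would then give $\int b^2d\eta=0$, which is false. So $f$ is
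constant for $|w|\leq1$, hence everywhere by the continuation principle. It is
produced by a field linear in $x$.

\emph{Scalar sector.} Let $f=\mathcal A^i=0$, and put $U=|d\rho|^2$,
$Q=d\rho\cdot d\varphi$, $P=|d\varphi|^2$, all operations referring to $\gamma$.
The equations \eqref{E} imply
\[
\nabla^2\rho=-d\rho\otimes d\rho-\tfrac12d\varphi\otimes d\varphi
+\tfrac14(P-2V-2U)\gamma,\qquad\square\varphi=V'-2Q .
\]
Contracting the first one with $\nabla\rho$, and then taking a divergence, we get
\begin{align}
dU&=(\tfrac12P-V-3U)\,d\rho-Q\,d\varphi,\label{dU}\\
\square U&=6Q^2-2V'Q+\tfrac14P^2+\tfrac12P(V+U)-(\tfrac12P-V-3U)(V+5U).
\label{boxU}
\end{align}
These are differential consequences of \eqref{E}, so their linearizations hold
for linearized solutions.

For the bubble, $d\rho\wedge d\varphi\neq0$ everywhere, including at $w=\pm1$.
After subtracting some $\cG X$ of exponent $\sigma$ we can assume
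$\delta\rho=\delta\varphi=0$, and use $(\rho,\varphi)$ as coordinates. Then $U$,
$Q$, $P$ are the components of $\gamma^{-1}$. Their background values $U_0$,
$Q_0$, $P_0$ depend only on $\varphi$. With $\upsilon=\delta U$, \eqref{dU} gives
\[
\delta Q=-\partial_\varphi\upsilon,\qquad
\delta P=2\partial_\rho\upsilon+6\upsilon .
\]
It is therefore enough to prove that $\upsilon=0$. Linearizing the equation that
\eqref{boxU} gives for $U-U_0(\varphi)$, we find
\begin{equation}\label{ups}
\begin{split}
\square\upsilon={}&(2V'-10Q_0)\partial_\varphi\upsilon
-(V+5U_0)\partial_\rho\upsilon\\
&+(P_0+V+U_0+2\partial_\varphi Q_0)(\partial_\rho\upsilon+3\upsilon)
+\tfrac12P_0\upsilon .
\end{split}
\end{equation}
In the wall, let $h=b'/b$ and $p=\varphi_0''/\varphi_0'$, with derivatives in
$\eta$. We have $\rho=\tau+\log b$, so $\partial_\rho=\partial_\tau$ and
$\varphi_0'\partial_\varphi=\partial_\eta-h\partial_\tau$. Moreover
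\begin{gather*}
b^2U_0=h^2-1,\qquad b^2Q_0=h\varphi_0',\qquad b^2P_0=\varphi_0'^2,\\
V=\tfrac12P_0-3U_0,\qquad b^2V'(\varphi_0)=(p+2h)\varphi_0',\qquad
h'=h^2-1-\tfrac12\varphi_0'^2 .
\end{gather*}
Thus \eqref{ups} becomes
\[
\partial_\eta^2\upsilon+(6h-2p)\partial_\eta\upsilon-\partial_\tau^2\upsilon
-2\partial_\tau\upsilon=(2\varphi_0'^2-12h^2+6hp)\upsilon,
\]
and $q=b^3\upsilon/\varphi_0'$ solves
\[
(\partial_\tau^2+2\partial_\tau+L)q=0 .
\]
For a pure mode, $q=e^{\sigma\tau}q_0(\eta)$, where $q_0$ is
$(\cosh\eta)^{-1-\sigma}$ times a smooth function of $\tanh\eta$. So
$q_0\in H^2(\R)$ and $Lq_0=-\sigma(\sigma+2)q_0$. If $q_0\neq0$ this eigenvalue is
real. Then $\sigma$ is real and non-negative, and the eigenvalue is $\leq0$,
contrary to (H1). There is thus no non-zero pure mode in the wall, hence no
non-zero solution of exponent $\sigma$ there. The continuation principle, applied
to \eqref{ups}, gives $\upsilon=0$.
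\end{proof}

\section{Contraction from One Scale to the Next}

In this section $(M,g,\varphi)$ is a smooth maximal globally hyperbolic
development. The integer $k\geq10$ will be fixed in Lemma \ref{linear}. We choose
$1<v<r<R<R'$ with $v|\tanh\theta_\pm|<1$. The points of $\cO$ that can be reached
from $\{|t+1|\leq\frac12,\ |y|\leq2\}$ by a future directed curve with
$|dy/dt|\leq v$ then form a bounded set. We take $C_1\geq10$ such that
$|t|+|y|\leq C_1-1$ on this set, and $\Lambda>C_1/(R-1)$. We put
\begin{gather*}
\cB=\{-2\Lambda\leq t\leq-\tfrac12,\ |y|\leq R|t|\},\qquad
\cC=\{|t+1|\leq c_*,\ |y|\leq r+c_*\},\\
\cK_d=\{|t|+|y|\leq C_1,\ \operatorname{dist}((t,y),\R^4\setminus\cO)\geq d\},
\end{gather*}
where $c_*>0$ is so small that $\cC$ lies in the interior of $\cB$, and $d>0$ is
small.

An \emph{$\eps$-chart} modelled on $(g_A,\varphi_A)$ is a smooth embedding
$\psi:\cB\to M$ that preserves the time orientation, sends each slice $t=const$
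to an acausal set, and satisfies
\[
\|\psi^*(g,\varphi)-(g_A,\varphi_A)\|_{H^k(\cB)}\leq\eps .
\]
Its \emph{core} is $\psi(\cC)$. For (W) and (D) the potential of $(M,g,\varphi)$
is $V$. For (K) we allow any potential $\widetilde V$ such that
\begin{equation}\label{smallV}
\|\widetilde V\|_{C^{k+1}(I)}\leq\eps^2,
\end{equation}
where $I$ is a compact neighbourhood of the values of $\varphi_0$ for
$-2\Lambda\leq t\leq-d/2$. The symbols $o(1)$ and $o(\eps)$ refer to the limit
$(\eps,A)\to0$ with all other parameters fixed. They are uniform with respect to
the solution and the chart.

We use two classical facts. The first is Cauchy stability for quasilinear wave
equations near a smooth solution, together with the propagation of the wave gauge
\cite{Rbook}. The second is that a compact acausal spacelike hypersurface with
boundary lies in a spacelike Cauchy hypersurface of $M$ \cite{BS}. Consequently
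\cite{CBG}, any globally hyperbolic development of the data on its interior
embeds isometrically in $M$, with causally convex image.

\begin{Lemma}\label{extend}
Fix $d$ small and $\vartheta<1$. If $\eps$ and $|A|$ are small, an $\eps$-chart
$\psi$ determines a smooth embedding $\psi'$ of a neighbourhood of $\cK_d$ into
$M$ with the following properties.
\begin{itemize}
\item[(a)] $\psi'^*g$ satisfies the wave gauge condition
$g^{\mu\nu}(\Gamma(g)-\Gamma(g_A))^\alpha_{\mu\nu}=0$. The function
$u=(F^{-2}(\psi'^*g-g_A),\psi'^*\varphi-\varphi_A)$ is bounded by $C_d\eps$ in
$H^k(\cK_d)$, and so is $(u,\partial_tu)$ in $H^k\times H^{k-1}$ on each slice of
$\cK_d$. Decreasing $d$ extends $\psi'$.
\item[(b)] If $|t-t'|\leq\vartheta|y-y'|$ for all pairs of points of a subset of
$\cK_d$, its image is acausal.
\item[(c)] $\psi'^{-1}\circ\psi=\mathrm{id}+o(1)$ in $C^1$ near
$\cC\cup\{(-5,0)\}$.
\end{itemize}
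\end{Lemma}

\begin{proof}
By Fubini's theorem there is $t_*\in\,]-2\Lambda,-\Lambda[$ such that the
derivatives of order $\leq k$ of $\psi^*(g,\varphi)-(g_A,\varphi_A)$ are
$O(\eps)$ in $L^2$ on the slice $t=t_*$. There we keep $g_{\mu\nu}$,
$\partial_tg_{ij}$, $\varphi$, $\partial_t\varphi$, and we choose
$\partial_tg_{0\mu}$ so that the gauge condition holds. This is an algebraic
change of size $O(\eps)$ in $H^{k-1}$, and it does not affect the geometric data.

The Minkowskian past of $\cK_d$, cut at $t=t_*$, is a compact subset of $\cO$.
Its base lies in the ball of radius $C_1+|t_*|<R|t_*|$. By Cauchy stability the
reduced equations have a solution satisfying (a) on a globally hyperbolic
neighbourhood of this set. It solves \eqref{E}, so it embeds in $M$ with causally
convex image, and this embedding is $\psi'$. Its causal curves satisfy
$|dy/dt|\leq1+o(1)$, which gives (b).

The maps $\psi$ and $\psi'$ agree to first order on $t=t_*$. Take a point near
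$\cC\cup\{(-5,0)\}$ and a frame at this point. Transport the frame back to
$t=t_*$ along the $\psi^*g$-geodesic with velocity $-\partial_t$, which stays in
$\cB$. Then transport it forward, for the same parameter, along the corresponding
$\psi'^*g$-geodesic. The result represents the same point and frame of $M$. Both
metrics tend to $g_0$ in $C^2$, so (c) follows.
\end{proof}

On $\cN$ the reduced equations take the form
\begin{equation}\label{red}
\cP u:=\square_mu+|t|^{-1}a^\mu(w)\partial_\mu u+|t|^{-2}a(w)u
=G^{\mu\nu}\partial_\mu\partial_\nu u+\mathcal Q .
\end{equation}
Here $\cP$ is the linearization at the model, and $a^\mu$, $a$ are smooth
matrices. The scalar coefficients $G^{\mu\nu}(t,A,u)$ are smooth and vanish for
$A=0$, $u=0$. The term $\mathcal Q$ is a smooth function of size
$O\big((|A|+|u|+|\partial u|)(|u|+|\partial u|)\big)$, to which the contribution
of $\widetilde V$ is added in case (K).

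Let $\cX^j=H^j\times H^{j-1}$ on the ball of radius $R'$, with norm
$\|\cdot\|_j$. For $t=-e^{-s}$ we write
$\mathbf u(s)=(u,|t|\partial_tu)(t,|t|\,\cdot)$. The boundary of $\cN$ is
spacelike, so the equation $\cP u=0$ defines a semigroup $\cT_s$ on each $\cX^j$,
with no boundary condition. Let $\mathcal Y\subset\cX^k$ be the closed invariant
subspace of the data whose solution satisfies the linearized gauge condition. The
gauge vector solves a homogeneous wave equation, so it suffices to require this
for small $s$. These solutions solve the linearization of \eqref{E}.

\begin{Lemma}\label{linear}
If $k$ is large, there are a projection $\Pi$ of finite rank on $\cX^k$,
commuting with $\cT_s$, and $\delta\in\,]0,1[$ such that
$\|\cT_s(1-\Pi)\|\leq Ce^{-\delta s}$. The solutions with data in
$\Pi\mathcal Y$ are smooth, and have the form $\cG X+u_{B,c}$.
\end{Lemma}

\begin{proof}
Consider the scale invariant energy
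\[
\mathcal E=|t|^{2k-3}\sum_{|\beta|=k-1}\int_{|y|\leq R'|t|}
|\nabla_{t,y}\partial_y^\beta u|^2dy .
\]
We commute $\cP$ with $\partial_y^\beta$, which commutes with $\square_m$. The
only other term containing $k$ derivatives of $u$ is
$|t|^{-1}a^\mu\partial_\mu\partial_y^\beta u$, and the flux through
$\partial\cN$ has the good sign. Hence
\[
\frac{d\mathcal E}{ds}\leq(3-2k+C_0)\mathcal E
+C_k\mathcal E^{1/2}\|\mathbf u\|_{k-1},
\]
with $C_0$ independent of $k$. For all large $k$ we deduce
\begin{equation}\label{LY}
\begin{split}
\|\mathbf u(s)\|_k^2\leq{}&Ce^{-2s}\|\mathbf u(0)\|_k^2
+C\|\mathbf u(s)\|^2_{k-1}\\
&+C\int_0^se^{-2(s-s')}\|\mathbf u(s')\|_{k-1}^2ds' .
\end{split}
\end{equation}
In particular $\|\cT_1^n\mathbf u\|_k\leq Ce^{-n}\|\mathbf u\|_k
+C_n\|\mathbf u\|_{k-1}$. The embedding $\cX^k\subset\cX^{k-1}$ is compact, so by
Hennion's theorem \cite{He} this inequality bounds the essential spectral radius
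of $\cT_1$ by $e^{-1}$. The spectrum in $|\zeta|>e^{-1}$ thus consists of
isolated eigenvalues of finite multiplicity. We let $\Pi$ be the Riesz projection
for $|\zeta|\geq1$, and the decay estimate follows.

The same construction works on $\cX^j$ for $j>k$. The kernel of the projection
consists of the data whose solution decays, so the projection on $\cX^j$ is the
restriction of $\Pi$. By density the two have the same finite-dimensional range.
Hence the range of $\Pi$ corresponds exactly to the finite sums of smooth
solutions with exponents in $\Re\sigma\geq0$.

The resolvent of $\cT_1$ preserves $\mathcal Y$ for large $\zeta$, and then on
the resolvent set in $|\zeta|>e^{-1}$ by analytic continuation. So
$\Pi\mathcal Y=\mathcal Y\cap\operatorname{Ran}\Pi$. This space is invariant
under $S$, and under the translation generators, which raise exponents by one.
Theorem \ref{modes} applies to it.
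\end{proof}

We fix one such $k$ for the three models. The nonlinear step is as follows.

\begin{Theorem}\label{contract}
Let $\lambda>0$ be small enough, and then $d>0$ small enough. For $\eps$ and
$|A|$ small the following holds. Let $\psi$ be an $\eps$-chart, and let $y_0$ be
a translation of the model with $|y_0|\leq4$. There is an embedding
$\Theta:\cB\to\cK_d$ such that
\[
\Theta(t,y)=(\lambda t,\ y_0+\lambda y)+o(1)\quad\text{in }C^1,
\]
and $\psi'\circ\Theta$ is an $\eps/2$-chart. For (W) and (D) the solution and the
model are unchanged. For (K) it is a chart for $(\lambda^{-3}g,\varphi-c')$
modelled on $(g_{A'},\varphi_{A'})$, where $|A'-A|\leq C\eps$ and
$c'=\sqrt{3/2}\,|\log\lambda|+o(1)$.
\end{Theorem}

\begin{proof}
We translate $y_0$ to $0$ and work on $\cN\cap\{-1\leq t\leq-\lambda/4\}$, which
lies in $\cK_d$ for small $d$. In this proof the constants $C$ do not depend on
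$\lambda$ or $d$. By Lemma \ref{extend}, $\|\mathbf u(0)\|_k\leq C\eps$.
Moreover, on each slice and in space-time, $G$ and $\partial G$ are $o(1)$ in
$H^{k-1}$, and $\mathcal Q=o(\eps)$ in $H^{k-1}$. So $\cP u=o(\eps)$ in
$H^{k-2}$, and
\begin{equation}\label{low}
\|\mathbf u(s)-\cT_s\mathbf u(0)\|_{k-1}=o(\eps).
\end{equation}

We claim that the distance from $\Pi\mathbf u(0)$ to $\Pi\mathcal Y$ is
$o(\eps)$. Take any sequence of solutions with $(\eps_n,A_n)\to0$. A subsequence
of $\mathbf u_n(0)/\eps_n$ converges to some $\mathbf v$, weakly in $\cX^k$ and
strongly in $\cX^{k-1}$. By \eqref{low} we can divide the gauge condition by
$\eps_n$ and pass to the limit, so $\mathbf v\in\mathcal Y$. Since $\Pi$ has
finite rank, $\Pi\mathbf u_n(0)/\eps_n\to\Pi\mathbf v$. This proves the claim.

There is therefore a solution $\bar u=\cG X+u_{B,c}$ of $\cP\bar u=0$ whose data
lie in $\Pi\mathcal Y$, within $o(\eps)$ of $\Pi\mathbf u(0)$. We choose
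$(X,B,c)$ linearly in these data, so that they are $O(\eps)$ in every $C^j$ norm.
By \eqref{low} and Lemma \ref{linear}, $\tilde u=u-\bar u$ satisfies
$\|\tilde{\mathbf u}(s)\|_{k-1}\leq Ce^{-\delta s}\eps+o(\eps)$. To recover the
last derivative, note that
\[
\cP\tilde u-G^{\mu\nu}\partial_\mu\partial_\nu\tilde u
=G^{\mu\nu}\partial_\mu\partial_\nu\bar u+\mathcal Q=o(\eps)
\quad\text{in }H^{k-1},
\]
because $\bar u$ is smooth. The energy estimate for the principal part $m-G$
shows that $\tilde u$ satisfies \eqref{LY} up to an error $o(\eps^2)$. Hence
$\|\tilde{\mathbf u}(s)\|_k\leq Ce^{-\delta s}\eps+o(\eps)$. The equation
controls the higher time derivatives. For $3\Lambda\lambda\leq1$ we obtain
\begin{equation}\label{rem}
\|\tilde u(\lambda\,\cdot)\|_{H^k(\cB')}\leq C\lambda^\delta\eps+o(\eps),\qquad
\cB':=\cN\cap\{-3\Lambda\leq t\leq-\tfrac14\}.
\end{equation}

Put $A'=A+B$ and $\Theta=(\mathrm{id}-X)\circ D_\lambda^{A'}$, with $B=0$, $c=0$
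for (W) and (D). By Taylor's formula, the following hold up to $o(\eps)$ in
$C^k$. Adding $u_{B,c}$ turns $(g_A,\varphi_A)$ into $(g_{A'},\varphi_{A'}+c)$,
and pulling back by $\mathrm{id}-X$ cancels $\cG X$. The map $D^{A'}_\lambda$
preserves the model, except in case (K) for the factor $\lambda^3$ and the shift
$\beta_{A'}|\log\lambda|$. Finally $\lambda^{-1}\Theta$ tends to the identity in
$C^{k+1}$, so it maps $\cB$ into $\cB'$. By \eqref{rem}, the error of the new
chart is at most $C\lambda^\delta\eps+o(\eps)$. This is less than $\eps/2$ if
$C\lambda^\delta\leq1/4$ and $(\eps,A)$ is small. The slices of the new chart are
acausal by Lemma \ref{extend} (b).
\end{proof}

\section{The Big Crunch and the False Vacuum}

Let $\gamma$ be a future inextendible causal curve meeting the core of an
$\eps$-chart $\psi$. In the coordinates $\psi'$ it starts within $o(1)$ of $\cC$,
and its speed is at most $v$ while it stays in $\cK_d$. For (D) and (K) it
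therefore reaches a point $(-\lambda,y_0)$ with $|y_0|\leq4$. For (W), suppose
that it reaches a point $(-\lambda,x_0,z_0)$ with $|z_0|\leq r\lambda$, and put
$y_0=(x_0,0)$. In each case this point lies in the core of the $\eps/2$-chart
given by Theorem \ref{contract}. We call the arc just described a \emph{step}.

We say that the solution \emph{converges along $\gamma$} to a model if $\gamma$
meets the cores of $C2^{-n}$-charts modelled on it, at points that leave every
compact set. For a Kasner model we allow a constant rescaling of $g$, and a sign
and a shift of $\varphi$, in each chart.

\begin{Lemma}\label{complete}
In cases (W) and (D), let $\lambda$ and then $\eps$ be small. If $\gamma$ makes
infinitely many successive steps, they cover its whole future. If moreover
$\gamma$ is a geodesic, it is future complete.
\end{Lemma}

\begin{proof}
Let $\psi_n$ be the successive charts, $p_n$ the initial point of the $n$-th
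step, and $q_n=\psi_n(-5,0)$. Then $q_n$ lies in the past of $p_n$. In the
coordinates $\psi_n'$, the points $q_n$ and $q_{n+1}$ are close to $(-5,0)$ and
$(-5\lambda,y_0)$. They are joined by a timelike segment whose length is bounded
below. So the Lorentzian distance from $q_0$ to $p_n$ tends to infinity. Since
$M$ is globally hyperbolic, $p_n$ leaves every compact set.

Let $\gamma$ be a geodesic with affine parameter $s$, and let $e_n$ be the value
of $dt/ds$ at $p_n$ in the chart $\psi_n$. In the coordinates $\psi'_n$ the
geodesic equation gives
\[
\Big|\frac d{dt}\log\Big(F^2\frac{dt}{ds}\Big)\Big|\leq
C_\lambda\Big(\eps+|g(\gamma',\gamma')|\Big(\frac{dt}{ds}\Big)^{-2}\Big),
\]
and the right side is bounded because $\gamma'$ is causal. Hence $dt/ds$ stays
comparable to $e_n$ during the step. The step has affine length at least
$1/(C_\lambda e_n)$, and $e_{n+1}\leq C_\lambda e_n$. If $e_n$ is large,
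$F^2dt/ds$ is almost constant. During the step $F$ is multiplied by at least
$1/(C\lambda)$, with $C$ independent of $\lambda$, and the next chart divides $t$
by $\lambda$. In that case $e_{n+1}\leq C'\lambda e_n\leq e_n$. So $(e_n)$ is
bounded and the affine length is infinite.
\end{proof}

We fix $\lambda<1/2$ for which Theorem \ref{contract} and Lemma \ref{complete}
hold. The next theorem is local in space. Its second part is a form of a theorem
of Ringstr\"om \cite{Ri}.

\begin{Theorem}\label{local}
There are $\eps_0>0$ and $p>0$ with the following property. Let $\gamma$ be a
future inextendible causal curve in a maximal development for \eqref{E}.
\begin{itemize}
\item[(1)] Let $\varsigma=\pm1$ and $\ell^2(1+|c|)^p\leq\eps_0^3$. Suppose that
$\gamma$ meets the core of an $\eps_0$-chart for
$(\ell^{-2}g,\varsigma\varphi-c)$ modelled on (K). Then the future of $\gamma$
has finite length. Along it, $\varsigma\varphi$ and the Kretschmann scalar tend
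to $+\infty$, and the scalar curvature tends to $-\infty$. The solution converges
along $\gamma$ to a Kasner solution whose exponents are $1/3+O(\eps_0)$.
\item[(2)] Suppose that $\gamma$ meets the core of an $\eps_0$-chart modelled on
(D). From then on $|\varphi-\varphi_f|\leq C\eps_0$ along $\gamma$. Moreover
$\varphi\to\varphi_f$, and the solution converges along $\gamma$ to de Sitter
space. If $\gamma$ is a geodesic, it is future complete.
\end{itemize}
\end{Theorem}

\begin{proof}
For (2) we iterate Theorem \ref{contract}, and apply Lemma \ref{extend} (a) and
Lemma \ref{complete}.

For (1), the iteration produces $2^{-n}\eps_0$-charts for
$(\ell_n^{-2}g,\varsigma\varphi-c_n)$, modelled on $(g_{A_n},\varphi_{A_n})$,
with $A_0=0$ and
\[
\ell_n^2=\lambda^{3n}\ell^2,\qquad C^{-1}n\leq c_n-c\leq Cn,\qquad
|A_{n+1}-A_n|\leq C2^{-n}\eps_0 .
\]
We check that it can be continued. First, $|A_n|\leq2C\eps_0$ stays small.
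Second, the rescaled solution has the potential
$\widetilde V_n=\ell_n^2V(\varsigma(\cdot+c_n))$. By (V) there is $p$ such that,
for $\eps_0$ small,
\[
\|\widetilde V_n\|_{C^{k+1}(I)}\leq C\lambda^{3n}\ell^2(1+|c|+Cn)^p
\leq C4^{-n}\eps_0^3\leq(2^{-n}\eps_0)^2 .
\]
This is \eqref{smallV}.

Near the $n$-th step, $\ell_n^{-2}g$ is close in $C^2$ to $|t|m$. The latter has
scalar curvature $-\frac32|t|^{-3}$, and its Kretschmann scalar is a positive
multiple of $|t|^{-6}$. So along this step the scalar curvature of $g$ is at most
$-\ell_n^{-2}/C$, its Kretschmann scalar is at least $\ell_n^{-4}/C$, and
$\varsigma\varphi=c_n+O(1)$. In particular the steps leave every compact set, so
they cover the future of $\gamma$. Their lengths are $O(\ell_n)$, which is
summable. Finally $A_n=A_\infty+O(2^{-n})$ with $|A_\infty|\leq2C\eps_0$.
\end{proof}

\section{Global Structure of the Perturbed Bubble}

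We can now describe the entire development.

\begin{Theorem}\label{main}
Let $V$ satisfy (V), let \eqref{bubble} be a bubble satisfying (H1) and (H2), and
let $\varphi_*>\Phi(1)$. There are an integer $k$ and $\eps>0$ with the following
property. Take smooth data on $S^3$ that satisfy the constraint equations and are
$\eps$-close to the nucleation data in $H^k\times H^{k-1}$. In their maximal
globally hyperbolic development $(M,g,\varphi)$, each future inextendible causal
curve $\gamma$ issued from the initial hypersurface is of exactly one of the
following types.
\begin{itemize}
\item[(i)] \emph{Crunch.} The length of $\gamma$ is finite. Along it $|\varphi|$
and the Kretschmann scalar tend to $+\infty$, and the scalar curvature tends to
$-\infty$. The solution converges along $\gamma$ to a Kasner solution with
positive exponents.
\item[(ii)] \emph{False vacuum.} $\varphi\to\varphi_f$, and the solution
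converges along $\gamma$ to de Sitter space.
\item[(iii)] \emph{Wall.} $\varphi$ stays in a compact subset of
$]\varphi_f,\varphi_*[$, and the solution converges along $\gamma$ to the
unperturbed bubble.
\end{itemize}
All three types occur. Every such curve that meets $\{\varphi\geq\varphi_*\}$ is
of type (i). The geodesics of types (ii) and (iii) are future complete. The same
statements hold towards the past, and $(M,g)$ is $C^2$-inextendible.
\end{Theorem}

Since $\Phi(1)$ is the value of the field on the light cone that bounds the
interior universe, the theorem says that every observer swallowed by the bubble
meets the singularity, however late it enters. By Proposition \ref{quartic} it
applies unconditionally to a family of quartic potentials. For another given
potential, (H1) and (H2) have to be checked. The case $V(\varphi_f)=0$, where the
exterior is asymptotically flat, is not covered.

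\begin{proof}[Proof of Theorem \ref{main}]
We take $R'$ so close to $1$ that $\varphi_f<\Phi(-R')$ and
$\Phi(R')<\varphi_*$, and we take $\eps_0$ small in Theorem \ref{local}. By
Proposition \ref{ode} we can fix $\kappa$ so small that the errors in
\eqref{limD} and \eqref{limK} are at most $\eps_0/2$ in $H^k(\cB)$, and
$\ell^2(1+|c|)^p\leq\eps_0^3$. Let $\Sigma_\pm\subset\cO$ be the half-hyperplanes
$\{\theta=\theta_\pm-\kappa\}$. Each of their points is $\chi^\pm(-1,0)$ for some
$o$. Decreasing $\kappa$, we may assume that $\Sigma_\pm$ lie above
$\{t<0,\ |z|\leq R'|t|\}$, and that $\chi^\pm(\cB)$ has Euclidean diameter less
than $1/2$ when $\chi^\pm(-1,0)$ lies in $\{|t|+|y|\leq C_1\}$.

\emph{The first chart.} The set $\{|w|<R_0\}\subset dS$ is globally hyperbolic,
with Cauchy hypersurface $\{X_0=0\}$. By Cauchy stability, a neighbourhood of any
given compact subset embeds in $M$ for $\eps$ small. The embedding $\Psi$ has
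causally convex image, and $\Psi^*(g,\varphi)=(g_0,\varphi_0)+O(\eps)$ in $H^k$.

On the Cauchy hypersurface $\Sigma_1=\{X_0=\sqrt{r^2-1}\}$ we have $|w|\leq r$. A
rotation of $(X_1,X_2,X_3)$ and a dilation bring any of its points to the
position $(t,x,z)=(-1,0,w)\in\cC$, and these isometries range in a compact set.
The corresponding copies of the slices of $\cB$ form a compact family of compact
acausal spacelike hypersurfaces, so they remain acausal for nearby metrics.
Hence each point of $\Psi(\Sigma_1)$ lies in the core of a $C\eps$-chart modelled
on (W). The curve $\gamma$ crosses $\Psi(\Sigma_1)$, and until then
$\Phi(-R')<\varphi<\Phi(R')$.

\emph{The alternative.} Suppose that $\gamma$ meets the core of an
$\eps'$-chart $\psi$ modelled on (W), with $\eps'\leq C\eps$. We follow it in the
coordinates $\psi'$ until it first meets one of the three sets
\[
\{t=-\lambda,\ |z|\leq r\lambda\},\qquad\Sigma_+,\qquad\Sigma_- .
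\]
The closure of the region below $\Sigma_+\cup\Sigma_-$ meets $\partial\cO$ only
along the edge $\{t=z=0\}$. A curve of speed at most $v$ that reaches
$\max(|t|,|z|)\leq(r-v)\lambda/(1+v)$ has already crossed the first set. So, for
some $d$ depending only on $\lambda$ and $\kappa$, the curve stays in the
interior of $\cK_d$ until it meets one of the three sets. It must meet one, since
$\cK_d$ is compact and $\gamma$ is inextendible.

In the first case $\gamma$ has made a step, and it meets the core of an
$\eps'/2$-chart modelled on (W). In the other two cases it passes through
$\psi'\circ\chi^\pm(-1,0)$, with $o$ in a fixed compact set. We take $d$ so small
that the corresponding sets $\chi^\pm(\cB)$ lie in $\cK_d$. The slices of
$\chi^\pm(\cB)$ lie in hyperplanes whose slopes are bounded away from $1$. By
Lemma \ref{extend} (a) and (b), $\psi'\circ\chi^\pm$ is then an $\eps_0$-chart of
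the kind required in Theorem \ref{local}, provided that $\eps$ is small. Thus
$\gamma$ is of type (i) if it meets $\Sigma_+$, and of type (ii) if it meets
$\Sigma_-$.

We repeat this alternative as long as the first case occurs. The smallness
required of $\eps$ does not depend on the number of repetitions. If the first
case always occurs, Lemma \ref{complete} shows that the solution converges along
$\gamma$ to the bubble, and that $\gamma$ is complete if it is a geodesic.

\emph{The values of the field.} A future directed curve of speed at most $v$ in
$\cO$ cannot leave the set $\mathcal F_\pm=\cO\cap\{\pm z>0,\ |z|+Rt\geq0\}$.
Among the three sets above, $\mathcal F_\pm$ meets only $\Sigma_\pm$. So a step
avoids both $\mathcal F_+$ and $\mathcal F_-$, and along it
$\Phi(-R')<\varphi<\Phi(R')$. This completes (iii), and shows that the three
types exclude one another. An arc that ends on $\Sigma_-$ avoids $\mathcal F_+$,
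and outside $\mathcal F_+$ we have $\varphi_0\leq\Phi(R)$ by Proposition
\ref{ode}. Together with Theorem \ref{local} (2), this gives $\varphi<\varphi_*$
along every curve of type (ii) or (iii).

\emph{All types occur.} Consider the first chart at a point of $\Sigma_1$ where
$w=\pm r$. In the coordinates $\psi'$, the line parallel to $\partial_t$ through
this point meets $\Sigma_\pm$. So there are points in the future of the initial
hypersurface that are interior to cores as in Theorem \ref{local} (1), and others
as in Theorem \ref{local} (2). A curve is of type (i), respectively (ii), exactly
when it meets the interior of such a core. The future timelike geodesics issued
from the initial hypersurface form a connected family, in which these two types
define disjoint non-empty open sets. Some geodesic is therefore of type (iii).

\emph{Inextendibility.} The bubble is invariant under $X_0\mapsto-X_0$, so
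everything above also holds towards the past. If $(M,g)$ had a proper $C^2$
extension, some timelike geodesic would leave $M$ in finite proper time, with
bounded scalar curvature (see \cite[Chapter 18]{Rbook}). Being incomplete, it
would be of type (i) in one of the two time directions. Its scalar curvature
would then be unbounded, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} L. F. Abbott, S. Coleman, \emph{The collapse of an anti-de Sitter
bubble}, Nucl. Phys. B 259 (1985), 170--174.

\bibitem{Ba} A. Bachelot, \emph{On the Klein-Gordon equation near a De Sitter
brane}, arXiv preprint (2014).

\bibitem{BS} A. N. Bernal, M. S\'anchez, \emph{Further results on the
smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math.
Phys. 77 (2006), 183--197.

\bibitem{BO} F. Beyer, T. A. Oliynyk, \emph{Localized big bang stability for the
Einstein-scalar field equations}, Arch. Ration. Mech. Anal. 248 (2024).

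\bibitem{BOZ} F. Beyer, T. A. Oliynyk, W. Zheng, \emph{Localized past stability
of the subcritical Kasner-scalar field spacetimes}, preprint (2025).

\bibitem{CBG} Y. Choquet-Bruhat, R. Geroch, \emph{Global aspects of the Cauchy
problem in general relativity}, Comm. Math. Phys. 14 (1969), 329--335.

\bibitem{CDL} S. Coleman, F. De Luccia, \emph{Gravitational effects on and of
vacuum decay}, Phys. Rev. D 21 (1980), 3305--3315.

\bibitem{DS} R. Donninger, B. Sch\"orkhuber, \emph{On blowup in supercritical
wave equations}, Comm. Math. Phys. 346 (2016), 907--943.

\bibitem{East} W. E. East, J. Kearney, B. Shakya, H. Yoo, K. M. Zurek,
\emph{Spacetime dynamics of a Higgs vacuum instability during inflation}, Phys.
Rev. D 95 (2017), 023526.

\bibitem{Esp} J. R. Espinosa et al., \emph{The cosmological Higgstory of the
vacuum instability}, arXiv:1505.04825.

\bibitem{FU} D. Fajman, L. Urban, \emph{Cosmic censorship near FLRW spacetimes
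with negative spatial curvature}, Anal. PDE 18 (2025).

\bibitem{FRS} G. Fournodavlos, I. Rodnianski, J. Speck, \emph{Stable big bang
formation for Einstein's equations: the complete sub-critical regime}, J. Amer.
Math. Soc. 36 (2023), 827--916.

\bibitem{FG} A. Franco-Grisales, \emph{Localized formation of quiescent big bang
singularities}, arXiv:2604.02104.

\bibitem{GMST} J. Garriga, X. Montes, M. Sasaki, T. Tanaka, \emph{Canonical
quantization of cosmological perturbations in the one-bubble open universe},
Nucl. Phys. B 513 (1998), 343--374.

\bibitem{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application
aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.

\bibitem{HV} P. Hintz, A. Vasy, \emph{The global non-linear stability of the
Kerr-de Sitter family of black holes}, Acta Math. 220 (2018), 1--206.

\bibitem{LS} K. D. Lozanov, M. Sasaki, \emph{Crunch from AdS bubble collapse in
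unbounded potentials}, arXiv:2411.07692.

\bibitem{Ma} G. Mavrogiannis, \emph{Quasilinear wave equations on
Schwarzschild-de Sitter}, arXiv:2111.09495.

\bibitem{OPR} H. Oude Groeniger, O. Petersen, H. Ringstr\"om, \emph{Formation of
quiescent big bang singularities}, arXiv:2309.11370.

\bibitem{Ri} H. Ringstr\"om, \emph{Future stability of the Einstein-non-linear
scalar field system}, Invent. Math. 173 (2008), 123--208.

\bibitem{Rbook} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity},
European Mathematical Society, 2009.

\bibitem{RS} I. Rodnianski, J. Speck, \emph{Stable big bang formation in
near-FLRW solutions to the Einstein-scalar field and Einstein-stiff fluid
systems}, Selecta Math. 24 (2018), 4293--4459.

\bibitem{Wo} W. W. Y. Wong, \emph{Stability and instability of expanding
solutions to the Lorentzian constant-positive-mean-curvature flow}, arXiv
preprint (2014).

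\end{thebibliography}

\end{document}
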